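\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

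\title[The Stein--Tomas theorem in every codimension]{Determinantal fractional integrals and a Stein--Tomas theorem in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1\le m\le d(d+1)/2$. We prove that almost every quadratic manifold of dimension $d$ and codimension $m$ satisfies the $L^2\to L^p$ Fourier extension estimate at $p=2+4m/d$. No manifold admits a smaller exponent. The integrability criterion of Christ and Mockenhaupt gives this result for $m<d$, but it never applies when $m>d$. Our main step is a sharp Hardy--Littlewood--Sobolev inequality for powers of the determinant on a generic space of symmetric matrices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fourier restriction in higher codimension}
Let $d\ge2$, let $\cS_d$ be the space of real symmetric $d\times d$ matrices, and put $N=\dim\cS_d=d(d+1)/2$. A subspace $\cT\subset\cS_d$ with basis $t_1,\dots,t_m$ defines the quadratic manifold
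\[
\{(\xi,\langle t_1\xi,\xi\rangle,\dots,\langle t_m\xi,\xi\rangle):\xi\in\R^d\}\subset\R^{d+m}.
\]
Its Fourier extension operator is
\[
E_\cT f(t,x)=\int_{\R^d}e^{i(\langle x,\xi\rangle+\langle t\xi,\xi\rangle)}f(\xi)\,d\xi,\qquad (t,x)\in\cT\times\R^d.
\]
The Stein--Tomas problem is to find the exponents $p$ for which
\begin{equation}\label{eq:ST}
\|E_\cT f\|_{L^p(\cT\times\R^d)}\lesssim\|f\|_{L^2(\R^d)}
\end{equation}
holds for all $f$ supported in the unit ball. Knapp's example forces
\[
p\ge p_c:=2+\frac{4m}{d}.
\]
For $m=1$, the work of Tomas, Stein and Strichartz \cite{Tom75,Str77} shows that $p_c$ is attained whenever $t_1$ is invertible.

In higher codimension the Fourier transform of the surface measure decays more slowly in the directions where $\det t=0$. Theorems that assume a uniform rate of decay, such as Greenleaf's \cite{Gre81}, therefore miss $p_c$ in general. Christ \cite{Chr82} and Mockenhaupt \cite{Moc96} took the determinant into account. Their method gives \eqref{eq:ST} for $p>p_c$ provided that
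\begin{equation}\label{eq:CM}
\int_{t\in\cT,\ |t|=1}|\det t|^{-\gamma}\,dt<\infty\qquad\text{for all }0<\gamma<m/d,
\end{equation}
and it gives the endpoint if $\gamma=m/d$ is allowed too. For $m=2$, Dendrinos, Mustata and Vitturi \cite{DMV25} matched \eqref{eq:CM} with the nonvanishing of Gressman's affine curvature \cite{Gre19}. See \cite{DV26} for recent work in that codimension.

Condition \eqref{eq:CM} holds for generic $\cT$ if $m\le d$. It fails for \emph{every} $\cT$ if $m>d$: then $\cT$ contains a nonzero singular matrix, near which $|\det t|^{-1}$ is not integrable. To our knowledge, in this range $p_c$ had been reached only for special subspaces, such as $\cT=\cS_d$ and other examples with a large symmetry group \cite{Moc96,Obe05}. Cao, Li, Miao and Pang have asked for the best extension estimates attainable in a given dimension and codimension (see the account in \cite{Deo26}). Our main theorem answers this for $L^2$ data on quadratic manifolds, and shows that the best estimate is also the typical one.

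\begin{theorem}\label{thm:main}
Let $d\ge2$ and $1\le m\le N$. For almost every $m$-dimensional subspace $\cT\subset\cS_d$,
\begin{equation}\label{eq:main}
\|E_\cT f\|_{L^{p_c}(\cT\times\R^d)}\lesssim\|f\|_{L^2(\R^d)}\qquad\text{for all }f\in L^2(\R^d).
\end{equation}
For such $\cT$, the estimate \eqref{eq:ST} holds for $f$ supported in the unit ball if and only if $p\ge p_c$.
\end{theorem}

\begin{rmk}
It is natural to expect \eqref{eq:main} for every $\cT$ with nonvanishing affine curvature. We do not prove this, and we do not treat manifolds that are not quadratic. For $d<m<N$ our hypotheses on $\cT$ are the explicit conditions (H1) and (H2) of Section \ref{sec:hyp}.
\end{rmk}

\subsection{Fractional integration}
Theorem \ref{thm:main} is mostly a consequence of the following inequality.

\begin{theorem}\label{thm:HLS}
Let $d<m\le N-2$. For almost every $m$-dimensional subspace $\cT\subset\cS_d$ and all $0<\theta<1$,
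\begin{equation}\label{eq:HLS}
\big\||\det|^{-\theta}*F\big\|_{L^q(\cT)}\lesssim\|F\|_{L^{q'}(\cT)},\qquad q=\frac{2m}{d\theta}.
\end{equation}
\end{theorem}

The exponent $q$ is dictated by scaling, and the kernel is not locally integrable for $\theta\ge1$.

Our starting point is the recent proof by Harris, Hou and Huang \cite{HHH26} of the endpoint in Mockenhaupt's restriction theorem for adjoint orbits \cite{Moc91}. They cut the Cartan subspace into dyadic level sets of the Weyl discriminant, in place of annuli. What remains is a Euclidean estimate on that subspace, which they derive from Clerc's theorem \cite{Cle87} that the level sets have finite volume. For a quadratic manifold, $\cT$ plays the part of the Cartan subspace and $\det t$ that of the discriminant. We use the same decomposition. However, for $m>d$ the set $\{|\det t|\le1\}$ has infinite volume. We replace the volume bound by a convolution estimate for this set, proved in three steps.

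First, the cone $\{\det t=0\}$ is swept out by the planes $\{t:tv=0\}$, $v\in S^{d-1}$. In Section \ref{sec:plane} we prove a sharp estimate for integration over the translates of these planes. Gressman's form \cite{Gre24} of the visibility lemma of Guth and Zhang \cite{Gut10,Zha18} reduces this to a testing condition. We verify that condition by passing to a system of quadratic forms in $d-1$ variables.

Second, in Section \ref{sec:sublevel} we move from the cone to the set $\{|\det t|\le1\}$ by means of finitely many one-dimensional maximal functions. This avoids a logarithmic loss and so preserves the endpoint.

Third, in Section \ref{sec:generic} we show that the hypotheses hold almost everywhere. The required moment is controlled by a spherical function of $\SL(n,\R)$, and Harish-Chandra's estimate leaves a piecewise linear inequality to check. This step is in the spirit of the temperedness criterion of Benoist and Kobayashi \cite{BK15}.

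Section \ref{sec:restriction} deduces Theorem \ref{thm:main} and treats the codimensions not covered by Theorem \ref{thm:HLS}.

\subsection{AI disclosure}
This paper, including its proofs, was written by an AI system.

\section{Notation}

\subsection{Symmetric matrices}
For a Euclidean space $V$, we write $\cS(V)$ for the symmetric bilinear forms on $V$. We identify them with self-adjoint operators and use the inner product $\tr(st)$. Subspaces carry the induced Lebesgue measure. ``Almost every'' refers to the rotation invariant probability measure on the Grassmannian, and $\E$ denotes expectation with respect to it.

We denote the absolute values of the eigenvalues of $t\in\cS_d$ by $h_1(t)\le\dots\le h_d(t)$. When $m>d$ we put
\[
d'=d-1,\qquad m'=m-d,\qquad N'=\frac{d(d-1)}2,\qquad \ell=N-m=N'-m'.
\]
A prime on a Lebesgue exponent denotes the dual exponent. Implied constants may depend on $\cT$ and on the exponents.

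\subsection{The plane transform}
For $v\in\R^d$, let $\pi_v:\cT\to\R^d$ be the map $t\mapsto tv$, and let $\cT_v$ be its kernel. If $\pi_v$ is onto, we disintegrate Lebesgue measure as $dt=d\sigma_{v,y}\,dy$ along the fibers $\pi_v^{-1}(y)$, and set
\[
\Pi F(v,y)=\int_{\pi_v^{-1}(y)}F\,d\sigma_{v,y}.
\]
A basis $\tau=(t_1,\dots,t_m)$ of $\cT$ is \emph{unimodular} if it spans a parallelepiped of volume one. For such a basis we define
\[
B_\tau(v,w)=(\langle t_jv,w\rangle)_{j=1}^m\in\R^m,\qquad
P_\tau(v)=B_\tau(v,e_1)\wedge\dots\wedge B_\tau(v,e_d),
\]
where $e_1,\dots,e_d$ is the standard basis of $\R^d$. Thus $|P_\tau(v)|^2$ is the sum of the squares of the $d\times d$ minors of $\pi_v$ in the basis $\tau$. For $|v|=1$ we let $\Lambda(v)=|P_\tau(v)|$, computed in an orthonormal basis. This is the Jacobian of $\pi_v$.

\subsection{Two hypotheses}\label{sec:hyp}
For a subspace $\cU\subset\cS(V)$ and $h\in\SL(V)$, let $J(h,\cU)$ be the factor by which the map $u\mapsto h^Tuh$ multiplies volume on $\cU$. The \emph{capacity} of $\cU$ is
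\[
\kappa(\cU)=\inf_{h\in\SL(V)}J(h,\cU)\in[0,1].
\]
Let $d<m<N$ and $|v|=1$. If $\Lambda(v)>0$, then $\cT_v$ is an $m'$-dimensional subspace of $\cS(v^\perp)$, and we put
\[
\fK(v)=\Lambda(v)\,\kappa(\cT_v).
\]
Otherwise we put $\fK(v)=0$. We extend $\Lambda$ and $\fK$ to be homogeneous of degree zero. Our hypotheses are the following.
\begin{enumerate}
\item[(H1)] For each nonzero $t\in\cT$, some element of $\cT$ is positive definite on $\ker t$.
\item[(H2)] $\int_{S^{d-1}}\fK(v)^{-s}\,dv<\infty$ for some $s>N'/\ell$.
\end{enumerate}
Condition (H1) makes sense for every $m$. It implies that $\det$ does not vanish identically on $\cT$: if $e$ is positive definite on $\ker t$, then $t+re$ is invertible for small $r\ne0$.

\section{Plane transform estimates}\label{sec:plane}

Throughout this section $d<m<N$ and (H2) holds. In particular $\pi_v$ is onto for almost every $v$.

\begin{proposition}\label{prop:plane}
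There is $\epsilon>0$ such that, for $1<b<2+\epsilon$,
\[
\|\Pi F\|_{L^b(S^{d-1}\times\R^d)}\lesssim\|F\|_{L^a(\cT)},\qquad \frac1a=1-\frac{d}{mb'}.
\]
\end{proposition}

We use the visibility lemma of Gressman \cite{Gre24}, which rests on \cite{Gut10,Zha18}. It applies to the zero sets of all polynomial maps, and we only need affine ones.

\begin{lemma}[\cite{Gre24}]\label{lem:vis}
Let $\psi\ge0$ be an integrable Borel function on $\cT$ with bounded support. After changing $\psi$ on a null set, one can find a Borel map $t\mapsto\tau(t)$ into the unimodular bases with the following property. Whenever $\pi_v$ is onto and $y\in\R^d$,
\[
\int_{\pi_v^{-1}(y)}\psi(t)^{1-d/m}\,|P_{\tau(t)}(v)|\,d\sigma_{v,y}(t)\le C_m\Big(\int_\cT\psi\Big)^{1-d/m}.
\]
\end{lemma}

The next lemma is a first order version of a device from \cite{Gre19}. It attaches a tangent ellipsoid to an arbitrary measurable set.

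\begin{lemma}\label{lem:tangent}
Let $\Phi:\R^d\to\R^n$ be a polynomial immersion of degree at most $d$. Suppose that $|\Phi|\le2$ on a set $\Omega$ with $0<|\Omega|<\infty$. Then there is $v\in\Omega$ such that the ellipsoid
\[
\cC=\{X\in\R^d:|\partial_X\Phi(v)|\le1\}
\]
has volume $|\cC|\gtrsim_{d,n}|\Omega|$.
\end{lemma}

\begin{proof}
Any $d$ components of $\Phi$ define a map $\R^d\to\R^d$. By B\'ezout's theorem, it is at most $d^d$-to-one on the set where its Jacobian is nonzero. The area formula shows that every $d\times d$ minor of $d\Phi$ has integral $O(1)$ in absolute value over $\Omega$. Hence at some $v\in\Omega$ all these minors are $O(1/|\Omega|)$. The volume of $\cC$ is comparable to the reciprocal of the largest minor.
\end{proof}

Let $\cA=\{v\in\R^d:1\le|v|\le2\}$.

\begin{lemma}\label{lem:testing}
There is $\epsilon>0$ such that, uniformly over unimodular bases $\tau$ and $0<\eta\le1$,
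\[
\big|\{v\in\cA:\eta/2<|P_\tau(v)|\le\eta\}\big|\lesssim\eta^{1+\epsilon}.
\]
\end{lemma}

\begin{proof}
We drop the subscript $\tau$. For $\lambda,c>0$, let
\[
\Omega=\{v\in\cA:\ \eta/2<|P(v)|\le\eta,\quad\lambda/2<|B(v,v)|\le\lambda,\quad\fK(v)\ge c\}.
\]
We claim that
\begin{equation}\label{eq:two}
|\Omega|\lesssim\min\Big\{\frac{\lambda^d}{\eta},\ \frac\eta\lambda\Big(\frac\eta c\Big)^{d'/m'}\Big\}.
\end{equation}
Assume $|\Omega|>0$. Apply Lemma \ref{lem:tangent} to $\Phi(v)=(v/2,\,P(v)/\eta,\,B(v,v)/\lambda)$. We get $v\in\Omega$ and an ellipsoid $\cC$ with $|\cC|\gtrsim|\Omega|$ such that
\begin{equation}\label{eq:C}
|X|\le2,\qquad|\partial_XP(v)|\le\eta,\qquad|B(v,X)|\le\lambda\qquad\text{for }X\in\cC.
\end{equation}
The ellipsoid $\cE=\{w:|B(v,w)|\le1\}$ has volume comparable to $1/|P(v)|\asymp1/\eta$. Since $\cC\subset\lambda\cE$, the first bound in \eqref{eq:two} follows.

For the second bound, choose $w_1,\dots,w_d\in\R^d$ so that the vectors $B(v,w_i)$ are orthonormal. Then
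\[
P(\cdot)=\pm|P(v)|\,B(\cdot,w_1)\wedge\dots\wedge B(\cdot,w_d).
\]
Let $\operatorname{pr}$ be the orthogonal projection of $\R^m$ onto the complement of $B(v,\R^d)$. Differentiating the last identity and discarding the component along $P(v)$ gives
\[
|\partial_XP(v)|^2\ge|P(v)|^2\sum_{i=1}^d|\operatorname{pr}B(X,w_i)|^2.
\]
By \eqref{eq:C}, we have $|\operatorname{pr}B(X,w)|\lesssim1$ for $X\in\cC$ and $w\in\cE$.

Let $\cB=\{\sum_jz_jt_j:|z|\le1\}$, an ellipsoid in $\cT$ of volume comparable to $1$. An element $\sum_jz_jt_j$ lies in $\cT_v$ exactly when $z\perp B(v,\R^d)$. Let $\cC'$ and $\cE'$ be the orthogonal projections of $\cC$ and $\cE$ onto $v^\perp$. We have shown that
\begin{equation}\label{eq:bilinear}
|\langle tX,w\rangle|\lesssim1\qquad\text{for }t\in\cB\cap\cT_v,\ X\in\cC',\ w\in\cE'.
\end{equation}
The volume of an ellipsoid is comparable to the volume of a central section times the volume of the projection along that section. Now $\cC$ is bounded, $\cE\cap\R v$ has length comparable to $1/\lambda$, and $|\pi_v\cB|\asymp|P(v)|$. Therefore
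\begin{equation}\label{eq:volumes}
|\cC'|\gtrsim|\Omega|,\qquad|\cE'|\asymp\frac\lambda\eta,\qquad|\cB\cap\cT_v|\asymp\frac{\Lambda(v)}\eta.
\end{equation}

Diagonalize $\cC'$ and $\cE'$ simultaneously. This gives conjugate semiaxes $x_i$ of $\cC'$ and numbers $\mu_i>0$ such that the $\mu_ix_i$ are conjugate semiaxes of $\cE'$. Since $t$ is symmetric, \eqref{eq:bilinear} yields
\[
|\langle tx_i,x_j\rangle|\lesssim\min(\mu_i^{-1},\mu_j^{-1})\le(\mu_i\mu_j)^{-1/2}.
\]
Let $h\in\GL(v^\perp)$, with $\det h>0$, send an orthonormal basis to the vectors $\mu_i^{1/2}x_i$. Then $(\det h)^2\asymp|\cC'||\cE'|$, and $t\mapsto h^Tth$ maps $\cB\cap\cT_v$ into a ball of radius $O(1)$. By the definition of capacity,
\[
\kappa(\cT_v)\,(\det h)^{2m'/d'}\,|\cB\cap\cT_v|\lesssim1.
\]
With \eqref{eq:volumes} this becomes $(|\Omega|\lambda/\eta)^{m'/d'}\lesssim\eta/\fK(v)\le\eta/c$, which proves \eqref{eq:two}.

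Note that $B(v,v)\ne0$ whenever $P(v)\ne0$. We sum \eqref{eq:two} over dyadic $\lambda$, using
\[
\sum_\lambda\min(A_1\lambda^d,A_2/\lambda)\lesssim A_1^{1/(d+1)}A_2^{d/(d+1)}
\]
and $dd'=2N'$. By (H2), the set $\{v\in\cA:\fK(v)<c\}$ has measure $O(c^s)$. Hence the measure in the statement is
\[
\lesssim\eta\,\big(\eta^{\ell}c^{-N'}\big)^{\frac2{m'(d+1)}}+c^s.
\]
Choose $c=\eta^u$ with $1/s<u<\ell/N'$. Both terms are then $O(\eta^{1+\epsilon})$ for some $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
Lemma \ref{lem:testing} and the homogeneity of $P_\tau$ give
\begin{equation}\label{eq:testing}
\sup_\tau\int_{S^{d-1}}|P_\tau(v)|^{1-b}\,dv<\infty\qquad\text{for }1<b<2+\epsilon.
\end{equation}
We may assume that $F\ge0$ has bounded support and $\|F\|_a=1$. Apply Lemma \ref{lem:vis} to $\psi=F^a$. Since $1/a=(1-d/m)/b'+1/b$, H\"older's inequality on a fiber gives, for almost every $(v,y)$,
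\[
\Pi F(v,y)^b\lesssim\int_{\pi_v^{-1}(y)}\psi(t)\,|P_{\tau(t)}(v)|^{1-b}\,d\sigma_{v,y}(t).
\]
Integrate first in $y$ and then in $v$, and apply \eqref{eq:testing} for each fixed $t$.
\end{proof}

\section{Sublevel set estimates}\label{sec:sublevel}

The goal of this section is the following criterion.

\begin{theorem}\label{thm:criterion}
Let $d<m<N$. If $\cT$ satisfies \textup{(H1)} and \textup{(H2)}, then \eqref{eq:HLS} holds for all $0<\theta<1$.
\end{theorem}

For $e\in\cT$ and $\delta>0$, define
\[
\cM_eF(t)=\sup_{\rho>0}\frac1{2\rho}\int_{-\rho}^\rho|F(t+re)|\,dr,\qquad
K_\delta(t)=\delta^{-d}\big|\{v\in S^{d-1}:|tv|\le\delta\}\big|.
\]
As $\delta\to0$, the kernel $K_\delta$ concentrates on the cone $\{\det t=0\}$. The next lemma holds for every $m$.

\begin{lemma}\label{lem:maximal}
Assume \textup{(H1)}. There are a cone $\Gamma_0\subset\cT$ on which $|\det t|\gtrsim|t|^d$, and a finite set $\Xi\subset\cT$, with the following property. For continuous $F\ge0$, $\lambda>0$ and $0\le\rho_1<\rho_2\le\infty$,
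\[
\int_{\substack{t\notin\Gamma_0,\ |\det t|\le\lambda\\ \rho_1\le|t|\le\rho_2}}F(t)\,dt
\lesssim\lambda\sum_{e\in\Xi}\liminf_{\delta\to0}\int_{\rho_1/4\le|t|\le4\rho_2}K_\delta(t)\,\cM_eF(t)\,dt.
\]
\end{lemma}

\begin{proof}
Let $t_0\in\cT$ be singular with $|t_0|=1$. Choose $e\in\cT$ positive definite on $\ker t_0$. This is an open condition, so we may take $\det e\ne0$. By compactness there is $c>0$ such that $\langle eu,u\rangle\ge c$ whenever $|t-t_0|\le c$ and $u$ is a unit eigenvector of $t$ with eigenvalue in $[-c,c]$.

The eigenvalues and unit eigenvectors of $t+re$ can be chosen analytic in $r$, and the derivative of an eigenvalue is $\langle eu,u\rangle$. So for $t$ close to $t_0$, the eigenvalue of modulus $h_1(t)$ reaches zero at some $r$ with $|r|\le h_1(t)/c$. By homogeneity, there is an open cone $\Gamma\ni t_0$ such that each $t\in\Gamma$ can be written as
\[
t=t'-re,\qquad\det t'=0,\qquad|r|\lesssim h_1(t),\qquad|re|\le|t|/2.
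\]
Put $\Delta(t')=h_2(t')\cdots h_d(t')$. Weyl's inequality gives $h_i(t')\lesssim h_i(t)$ for all $i$, and therefore
\begin{equation}\label{eq:root}
|r|\,\Delta(t')\lesssim|\det t|.
\end{equation}
Finitely many such cones cover the nonzero singular matrices in $\cT$. Let $\Gamma_0$ be the complement of their union, and let $\Xi$ be the set of the corresponding $e$.

Fix one pair $(\Gamma,e)$ and a line $L$ in the direction $e$. Since $\det e\ne0$, the line contains at most $d$ singular matrices. By \eqref{eq:root},
\begin{equation}\label{eq:line}
\int_{\substack{t\in L\cap\Gamma,\ |\det t|\le\lambda\\ \rho_1\le|t|\le\rho_2}}F\lesssim\lambda\sum_{t'}\frac{\cM_eF(t')}{\Delta(t')},
\end{equation}
where $t'$ runs over the singular points of $L$ with $\rho_1/2\le|t'|\le2\rho_2$. We may assume that $F$ is not identically zero on $L$. Then $\cM_eF>0$ on $L$, and a term with $\Delta(t')=0$ is read as $+\infty$.

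If $|t-t'|\le\delta/2$, then $|t'v|\le\delta/2$ implies $|tv|\le\delta$. Computing in an eigenbasis of $t'$, we find
\[
K_\delta(t)\gtrsim\delta^{-1}\prod_{i=2}^d\big(\delta+h_i(t')\big)^{-1}.
\]
The function $\cM_eF$ is lower semicontinuous. Hence the sum in \eqref{eq:line} is
\[
\lesssim\liminf_{\delta\to0}\int_{t\in L,\ \rho_1/4\le|t|\le4\rho_2}K_\delta\,\cM_eF.
\]
Integrate over the lines $L$ and use Fatou's lemma.
\end{proof}

We can now prove our substitute for the finite volume bound.

\begin{proposition}\label{prop:sublevel}
Under the hypotheses of Theorem \ref{thm:criterion}, for all $b$ sufficiently close to $2$ and all $\lambda>0$,
\[
\iint_{|\det(t-s)|\le\lambda}|F(t)G(s)|\,dt\,ds\lesssim\lambda\,\|F\|_{a_1}\|G\|_{a_2},
\qquad\frac1{a_1}=1-\frac d{mb'},\quad\frac1{a_2}=1-\frac d{mb}.
\]
\end{proposition}

\begin{proof}
By scaling we may take $\lambda=1$, and by density we may take $F,G\ge0$ continuous with compact support. The set $\Gamma_0\cap\{|\det t|\le1\}$ is bounded. Since $1/a_1+1/a_2=2-d/m>1$, Young's inequality handles its contribution.

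For the rest, apply Lemma \ref{lem:maximal} to $F(s+\cdot)$ with $\rho_1=0$ and $\rho_2=\infty$, and integrate against $G(s)$. By Fatou's lemma, it suffices to bound the following quantity uniformly in $\delta$:
\begin{multline*}
\iint K_\delta(t-s)\,\cM_eF(t)\,G(s)\,dt\,ds\\
=\int_{S^{d-1}}\iint\delta^{-d}\one_{|y-y'|\le\delta}\,\Pi(\cM_eF)(v,y)\,\Pi G(v,y')\,dy\,dy'\,dv
\lesssim\|\Pi(\cM_eF)\|_b\,\|\Pi G\|_{b'}.
\end{multline*}
Proposition \ref{prop:plane} applies to both $b$ and $b'$, and $\cM_e$ is bounded on $L^{a_1}$ because $a_1>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We decompose $\cT$ according to the size of the determinant and sum as in Bourgain \cite{Bou85}. For sets $A_1,A_2\subset\cT$ of finite measure, Proposition \ref{prop:sublevel} gives
\begin{align*}
\iint_{A_1\times A_2}|\det(t-s)|^{-\theta}\,dt\,ds
&\lesssim|A_1||A_2|\sum_{j\in\mathbb Z}2^{-j\theta}\min\Big\{1,\ 2^j|A_1|^{-\frac d{mb'}}|A_2|^{-\frac d{mb}}\Big\}\\
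&\lesssim|A_1|^{1-\frac{\theta d}{mb'}}|A_2|^{1-\frac{\theta d}{mb}}.
\end{align*}
This is a restricted weak type estimate for each $b$ near $2$. Marcinkiewicz interpolation between a value $b<2$ and a value $b>2$ gives \eqref{eq:HLS}, since $q'<q$.
\end{proof}

\section{Generic subspaces}\label{sec:generic}

In this section we check that (H1) and (H2) hold almost everywhere. Together with Theorem \ref{thm:criterion}, this proves Theorem \ref{thm:HLS}.

\begin{lemma}\label{lem:transversal}
Let $1\le m\le N$. For almost every $\cT$, the restriction map $\cT\to\cS(\ker t)$ is onto for every nonzero $t\in\cT$. In particular \textup{(H1)} holds.
\end{lemma}

\begin{proof}
The map $(z,t_1,\dots,t_m)\mapsto\sum_jz_jt_j$ from $(\R^m\setminus\{0\})\times\cS_d^m$ to $\cS_d$ is a submersion. By parametric transversality, for almost every tuple $(t_j)$ the resulting map on $\R^m\setminus\{0\}$ is transverse to each manifold of matrices of fixed rank. The tangent space to that manifold at $t$ is the kernel of the restriction map $\cS_d\to\cS(\ker t)$.
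\end{proof}

The proof of (H2) rests on an elementary inequality.

\begin{lemma}\label{lem:cut}
Let $n\ge3$ and $n_*=n(n+1)/2$, and let $\beta\in\R^n$ be nonconstant. Let $w_1,\dots,w_{n_*}$ list the numbers $\beta_a+\beta_b$ with $a\le b$. If $I\subset\{1,\dots,n_*\}$ and $2\le|I|\le n_*-2$, then
\[
\sum_{x\in I,\ y\notin I}|w_x-w_y|>2\sum_{a<b}|\beta_a-\beta_b|.
\]
\end{lemma}

\begin{proof}
Adding a constant to $\beta$ changes neither side, so we assume that $0$ is a median of the $w_x$. For $r\in\R$, let $A=\{x:w_x>r\}$ and $\nu(r)=\min(|A|,|A^c|)$. Then $\int\nu(r)\,dr=\sum_x|w_x|$. The left side of the lemma is the integral over $r$ of
\[
|I\cap A|\,|I^c\cap A^c|+|I\cap A^c|\,|I^c\cap A|.
\]
If all four sets are nonempty, this is at least $n_*-2$. If one is empty, it is the product of $|I|$ or $|I^c|$ with $|A|$ or $|A^c|$, so it is at least $2\nu(r)$.

The quantity $(2\nu(r)-n_*+2)_+$ equals $2$ on one gap between consecutive $w_x$ if $n_*$ is even, and equals $1$ on two gaps if $n_*$ is odd. It vanishes elsewhere. Let $g$ be the largest gap between consecutive values of the $\beta_a$. With $\beta$ in increasing order, the chain $2\beta_1,\ \beta_1+\beta_2,\ 2\beta_2,\dots,2\beta_n$ has steps at most $g$, so no gap between consecutive $w_x$ exceeds $g$. Hence
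\begin{equation}\label{eq:cut}
\sum_{x\in I,\ y\notin I}|w_x-w_y|\ge2\Big(\sum_x|w_x|-g\Big).
\end{equation}

The kernel $|x+y|-|x-y|=2\sgn(xy)\min(|x|,|y|)$ is positive semidefinite on $\R$. Therefore
\[
\sum_x|w_x|=\frac12\sum_{a,b}|\beta_a+\beta_b|+\sum_a|\beta_a|\ge\sum_{a<b}|\beta_a-\beta_b|+\sum_a|\beta_a|.
\]
We have $\sum_a|\beta_a|\ge g$. Since $n\ge3$, equality holds only if exactly one $\beta_a$ is nonzero. Outside this case the lemma follows from \eqref{eq:cut}. In this case $\sum_x|w_x|-g=ng$, while $\sum_{a<b}|\beta_a-\beta_b|=(n-1)g$, and again \eqref{eq:cut} suffices.
\end{proof}

\begin{lemma}\label{lem:moment}
Let $m'\ge1$ and $\ell\ge2$, and let $\cU$ be a uniformly random $m'$-dimensional subspace of $\cS_{d'}$. Then $\E\,\kappa(\cU)^{-s}<\infty$ for some $s>N'/\ell$.
\end{lemma}

\begin{proof}
Suppose first that $m'=1$, so that $\cU=\R u$ with $|u|=1$. The inequality of arithmetic and geometric means gives $\kappa(\cU)\ge|\det u|^{1/d'}$. The eigenvalue density of a Gaussian symmetric matrix is bounded by a polynomial times a Gaussian. So
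\begin{equation}\label{eq:detint}
|\det u|^{-\gamma}\text{ is integrable on the unit sphere of }\cS_n\text{ for all }n\text{ and all }\gamma<1.
\end{equation}
Any $s<d'$ will therefore do. This suffices because $N'/\ell=(\ell+1)/\ell\le3/2<d'$.

Now let $m'\ge2$, so that $d'\ge3$. We have $J(hh',\cU)\asymp J(h,\cU)$ for $h'$ in a fixed neighborhood of the identity. Hence
\begin{equation}\label{eq:haar}
\E\,\kappa(\cU)^{-s}\lesssim\int_{\SL(d',\R)}\E\,J(h,\cU)^{-s}\,dh.
\end{equation}
Write $h=k_1e^\beta k_2$ with $k_1,k_2$ orthogonal and $\beta$ diagonal of trace zero. The integrand depends only on $\beta$, and the Haar density is $O(\exp\sum_{a<b}|\beta_a-\beta_b|)$. In an orthonormal basis of $\cS_{d'}$, the map $u\mapsto e^\beta ue^\beta$ is the diagonal matrix $e^w\in\SL(N',\R)$, with $w$ as in Lemma \ref{lem:cut}.

We recall the spherical functions of $\SL(N',\R)$. Let $H$ be the Iwasawa projection for $KAN$, let $\rho$ be half the sum of the positive roots, and let $W$ be the permutation group. For real $\mu$, put
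\[
\varphi_\mu(g)=\int_Ke^{(\mu-\rho)(H(gk))}\,dk.
\]
Harish-Chandra's estimates \cite[\S4.6]{GV88} give
\begin{equation}\label{eq:HC}
\varphi_\mu(e^w)\lesssim(1+|w|)^C\exp\Big(\max_{\varpi\in W}\mu(\varpi w)-\max_{\varpi\in W}\rho(\varpi w)\Big).
\end{equation}
Take $\mu$ to be half the sum of the positive roots of the block diagonal subgroup $\GL(m')\times\GL(\ell)$. Then $(\rho-\mu)(H)=\frac{N'}2(H_1+\dots+H_{m'})$. Moreover $\exp(H_1(g)+\dots+H_{m'}(g))$ is the factor by which $g$ multiplies volume on the span of the first $m'$ basis vectors. Thus
\[
\E\,J(e^\beta,\cU)^{-N'/2}=\varphi_\mu(e^w)\lesssim(1+|w|)^C\exp\Big(-\frac12\min_{|I|=m'}\sum_{x\in I,\ y\notin I}|w_x-w_y|\Big).
\]
By Lemma \ref{lem:cut}, homogeneity and compactness, the right side is
\[
\lesssim\exp\Big(-\sum_{a<b}|\beta_a-\beta_b|-c|\beta|\Big)
\]
for some $c>0$. Since $J(e^\beta,\cU)\ge e^{-C|\beta|}$, the integral in \eqref{eq:haar} converges for some $s>N'/2\ge N'/\ell$.
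\end{proof}

\begin{proposition}\label{prop:generic}
If $d<m\le N-2$, then almost every $\cT$ satisfies \textup{(H2)}.
\end{proposition}

\begin{proof}
By Fubini's theorem and rotation invariance, it is enough to show that $\E\,\fK(v)^{-s}<\infty$ for one unit vector $v$ and some $s>N'/\ell$.

Let $\mathcal N$ be the orthogonal complement of $\cS(v^\perp)$ in $\cS_d$. It has dimension $d$. Up to a constant, $\Lambda(v)$ is the Jacobian of the orthogonal projection $\mathcal N\to\cT$. The orthogonal group of $\cS(v^\perp)$, acting trivially on $\mathcal N$, preserves both the law of $\cT$ and the value of $\Lambda(v)$. So $\cT_v$ is uniformly distributed and independent of $\Lambda(v)$. By Lemma \ref{lem:moment} and the bound $\kappa\le1$, we have $\E\,\kappa(\cT_v)^{-s}<\infty$ for all $s$ slightly larger than $N'/\ell$.

To find the law of $\Lambda(v)$, we may fix $\cT$ and let $\mathcal N$ be spanned by independent Gaussian vectors $\gamma_1,\dots,\gamma_d$. The Jacobian is then the volume spanned by their projections to $\cT$, divided by $|\gamma_1\wedge\dots\wedge\gamma_d|$. The denominator is independent of $\mathcal N$. The numerator is a product of independent $\chi$ variables with $m,m-1,\dots,m'+1$ degrees of freedom. Hence $\E\,\Lambda(v)^{-s}<\infty$ for $s<m'+1$. Finally $N'/\ell=1+m'/\ell<m'+1$, because $\ell\ge2$.
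\end{proof}

\section{Fourier restriction}\label{sec:restriction}

We now prove Theorem \ref{thm:main}. Let $U(t)$ be the unitary operator on $L^2(\R^d)$ with Fourier multiplier $e^{i\langle t\xi,\xi\rangle}$. By the $TT^*$ argument, \eqref{eq:main} is equivalent to the boundedness from $L^{p_c'}(\cT\times\R^d)$ to $L^{p_c}(\cT\times\R^d)$ of
\[
TF(t)=\int_\cT U(t-s)F(s)\,ds.
\]
For invertible $t$, the kernel of $U(t)$ has modulus $c_d|\det t|^{-1/2}$. Interpolating with unitarity gives
\[
\|U(t)\|_{L^{p_c'}\to L^{p_c}}\lesssim|\det t|^{-\theta_c},\qquad\theta_c=\frac12-\frac1{p_c}=\frac m{d+2m}.
\]
Since $2m/(d\theta_c)=p_c$, inequality \eqref{eq:HLS} with $\theta=\theta_c$ implies \eqref{eq:main}. Theorem \ref{thm:HLS} therefore settles the range $d<m\le N-2$.

\subsection{Codimension less than the dimension}
This case is due to Christ and Mockenhaupt. Let $m<d$. By \eqref{eq:detint} and Fubini's theorem, $|\det t|^{-m/d}$ is integrable on the unit sphere of almost every $\cT$. In polar coordinates, this says that $\{t\in\cT:|\det t|\le1\}$ has finite volume. Then $|\det|^{-\theta_c}\in L^{p_c/2,\infty}(\cT)$, and \eqref{eq:HLS} follows from the weak Young inequality.

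\subsection{Codimension equal to the dimension}
Let $m=d$, so that $\theta_c=1/3$ and $p_c=6$. If $d=2$, then $\det$ is a nondegenerate quadratic form on almost every $\cT$. If it is definite, the preceding argument applies. Otherwise it is a product of two independent linear forms, and we apply the one-dimensional Hardy--Littlewood--Sobolev inequality in each variable.

Let $d\ge3$, and let $\cT$ be as in Lemma \ref{lem:transversal}. The singular locus of the complex hypersurface $\{\det=0\}$ has codimension three in $\cS_d\otimes\mathbb C$. By Bertini's theorem, its generic projective plane section is a smooth curve. So we may also assume that $\det|_\cT$ has no linear factor.

By Lemma \ref{lem:transversal}, zero is a regular value of $(t,v)\mapsto tv$ on $(\cT\setminus\{0\})\times S^{d-1}$. Its preimage $Z$ is thus an analytic manifold of dimension $m-1$. The part of $Z$ where $t$ has corank $j$ has dimension $m-j(j+1)/2+j-1$, so the corank one part is dense. On that part, the projection $Z\to\cT$ is locally a parametrization of a piece of $\{\det=0\}$. No such piece lies in an affine hyperplane. By analyticity, the projection is of finite type at every point.

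Let $\chi\in C_c^\infty(\cT\setminus\{0\})$ be nonnegative and equal to $1$ for $1/4\le|t|\le8$. Then $\chi K_\delta$ converges weakly, as $\delta\to0$, to the pushforward $\sigma$ of a smooth compactly supported density on $Z$. Finite type gives $|\widehat\sigma(\zeta)|\lesssim(1+|\zeta|)^{-c}$ for some $c>0$ \cite[Ch.~VIII, \S3.2]{Ste93}. By Sobolev embedding, duality and interpolation, convolution with $\sigma$ maps $L^{q_1'}$ to $L^{q_2}$ whenever $(1/q_1,1/q_2)$ is close to $(1/2,1/2)$ and $1/q_1+1/q_2\le1$.

For these exponents and $0<\lambda\lesssim1$, Lemma \ref{lem:maximal} shows that convolution with the indicator function of
\[
\{t:1\le|t|\le2,\ |\det t|\le\lambda\}
\]
has norm $O(\lambda)$. Its norm from $L^1$ to $L^\infty$ is at most $1$. Interpolating, we get a norm $O(\lambda^{\theta'})$, with a fixed $\theta'$ slightly larger than $1/3$, for all $(1/q_1,1/q_2)$ in a full neighborhood of $(1/6,1/6)$. We sum over dyadic $\lambda$ and rescale. Convolution with $|\det t|^{-1/3}\one_{2^j\le|t|\le2^{j+1}}$ then has norm
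\[
\lesssim2^{jd(1/q_1+1/q_2-1/3)}
\]
throughout that neighborhood. Summing in $j$ as in the proof of Theorem \ref{thm:criterion} gives restricted weak type estimates on the line $1/q_1+1/q_2=1/3$ near $(1/6,1/6)$. Marcinkiewicz interpolation yields \eqref{eq:HLS} for $\theta=1/3$.

\subsection{The two largest codimensions}
It remains to treat $m\in\{N-1,N\}$ with $m>d$. If $m=N-1$, then almost every $\cT$ is the orthogonal complement of an invertible matrix $A$.

Suppose first that $A$ is definite. After a linear change of $\xi$, the space $\cT$ consists of the matrices of trace zero. Condition (H1) is clear, since $\ker t$ is a proper subspace. The function $\Lambda$ is a positive constant, and $\cT_v$ is the trace zero part of $\cS(v^\perp)$. For this hyperplane,
\[
J(h,\cT_v)=|(h^Th)^{-1}|/\sqrt{d'}\ge1.
\]
So $\fK$ is a positive constant, (H2) holds, and Theorem \ref{thm:criterion} applies.

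Now suppose that $A$ is indefinite or that $m=N$. Here we interpolate with powers of the determinant, as Mockenhaupt \cite{Moc96} does for prehomogeneous spaces. For $\Re z>(d-1)/2$ one has
\begin{equation}\label{eq:riesz}
\det(I-it)^{-z}=\frac1{\Gamma_d(z)}\int_{Y>0}e^{i\tr(tY)}e^{-\tr Y}(\det Y)^{z-\frac{d+1}2}\,dY,
\end{equation}
where $\Gamma_d(z)$ is a constant times $\prod_{j=0}^{d-1}\Gamma(z-j/2)$ \cite[Ch.~VII]{FK94}. Consider the analytic family
\[
T_zF(t)=\int_\cT\det(I-i(t-s))^{-z}\,U(t-s)e^{\Delta_x}F(s)\,ds,
\]
where $\Delta_x$ is the Laplacian on $\R^d$. The kernel of $U(t)e^{\Delta_x}$ is $O(|\det(I-it)|^{-1/2})$. So $T_z$ maps $L^1$ to $L^\infty$ when $\Re z=-1/2$.

When $\Re z=m/d$, we claim that $T_z$ is bounded on $L^2$. After conjugating by $U(t)$, it suffices to show that $\det(I-it)^{-z}$ has a bounded Fourier transform on $\cT$. If $m=N$, this is immediate from \eqref{eq:riesz}. If $m=N-1$, we need a bound, uniform in $Y$, for
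\[
\int_{\{r:\,Y+rA>0\}}\det(Y+rA)^{-1/d}\,dr.
\]
Let $(d_+,d_-)$ be the signature of $A$. If the domain is nonempty, it is a bounded interval $(r_-,r_+)$. The polynomial $\det(Y+rA)$ then has $d_+$ roots in $(-\infty,r_-]$ and $d_-$ roots in $[r_+,\infty)$. So the integral is at most
\[
|\det A|^{-1/d}\int_{r_-}^{r_+}(r-r_-)^{-d_+/d}(r_+-r)^{-d_-/d}\,dr.
\]
This is finite and independent of $r_\pm$, because $d_++d_-=d$ and $0<d_\pm<d$. The claim follows.

All these bounds grow at most exponentially in $|\Im z|$. By Stein's interpolation theorem, $T_0$ maps $L^{p_c'}$ to $L^{p_c}$. Parabolic rescaling replaces $e^{\Delta_x}$ by $e^{\epsilon\Delta_x}$ with the same norm, and we let $\epsilon\to0$. This completes the proof of \eqref{eq:main}.

\subsection{Sharpness}
If $f$ is supported in the unit ball, then $\|E_\cT f\|_\infty\lesssim\|f\|_2$. So \eqref{eq:main} gives \eqref{eq:ST} for all $p\ge p_c$. Conversely, let $f$ be the indicator function of $\{|\xi|\le\delta\}$. Then $|E_\cT f|\gtrsim\delta^d$ for $|x|\le c\delta^{-1}$ and $|t|\le c\delta^{-2}$. Thus \eqref{eq:ST} implies
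\[
\delta^{d-(d+2m)/p}\lesssim\delta^{d/2}\qquad\text{as }\delta\to0,
\]
which forces $p\ge p_c$. Theorem \ref{thm:main} is proved.

\begin{thebibliography}{DMV25}

\bibitem[BK15]{BK15} Y.~Benoist and T.~Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[Bou85]{Bou85} J.~Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985).

\bibitem[Chr82]{Chr82} M.~Christ, \emph{Restriction of the Fourier transform to submanifolds of low codimension}, Ph.D. thesis, University of Chicago, 1982.

\bibitem[Cle87]{Cle87} J.-L.~Clerc, \emph{Le comportement \`a l'infini des fonctions de Bessel g\'en\'eralis\'ees, II}, Adv. Math. \textbf{66} (1987).

\bibitem[Deo26]{Deo26} S.~Deodhar, \emph{$L^p$ integrability and spectral complexity of manifolds with higher codimension}, arXiv:2611.15970.

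\bibitem[DMV25]{DMV25} S.~Dendrinos, A.~Mustata and M.~Vitturi, \emph{A restricted 2-plane transform related to Fourier restriction for surfaces of codimension 2}, Anal. PDE \textbf{18} (2025).

\bibitem[DV26]{DV26} J.~Duncan and A.~Vargas, \emph{Sharp $L^4$ restriction estimates for surfaces of codimension two in $\R^5$}, arXiv:2607.16113.

\bibitem[FK94]{FK94} J.~Faraut and A.~Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem[Gre81]{Gre81} A.~Greenleaf, \emph{Principal curvature and harmonic analysis}, Indiana Univ. Math. J. \textbf{30} (1981).

\bibitem[Gre19]{Gre19} P.~T. Gressman, \emph{On the Oberlin affine curvature condition}, Duke Math. J. \textbf{168} (2019).

\bibitem[Gre24]{Gre24} P.~T. Gressman, \emph{Testing conditions for multilinear Radon--Brascamp--Lieb inequalities}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem[Gut10]{Gut10} L.~Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010).

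\bibitem[GV88]{GV88} R.~Gangolli and V.~S. Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.

\bibitem[HHH26]{HHH26} P.~Harris, J.~Hou and X.~Huang, \emph{Higher rank spectral projector estimates and a Stein--Tomas restriction theorem}, arXiv:2610.29721.

\bibitem[Moc91]{Moc91} G.~Mockenhaupt, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{25} (1991).

\bibitem[Moc96]{Moc96} G.~Mockenhaupt, \emph{Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Universit\"at Siegen, 1996.

\bibitem[Obe05]{Obe05} D.~M. Oberlin, \emph{A restriction theorem for a $k$-surface in $\R^n$}, Canad. Math. Bull. \textbf{48} (2005).

\bibitem[Ste93]{Ste93} E.~M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

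\bibitem[Str77]{Str77} R.~S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977).

\bibitem[Tom75]{Tom75} P.~A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).

\bibitem[Zha18]{Zha18} R.~Zhang, \emph{The endpoint perturbed Brascamp--Lieb inequalities with examples}, Anal. PDE \textbf{11} (2018).

\end{thebibliography}

\end{document}
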